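\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newcommand{\ca}{\mathcal A}
\newcommand{\cb}{\mathcal B}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\re}{Re}

\title{Affine $K(\pi,1)$ arrangements without obtuse angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A locally finite arrangement of affine hyperplanes parallel to the mirrors of a Weyl group is $K(\pi,1)$ as soon as no chamber has an obtuse dihedral angle. In particular, the admissible arrangements of Goldman and Huang are $K(\pi,1)$ in every dimension, unconditionally and without periodicity. The proof goes through a local criterion that also applies to complex arrangements.
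\end{abstract}

\maketitle

\section{Introduction}

An \emph{arrangement} is a locally finite set $\ca$ of affine complex hyperplanes in $\C^n$, and $M(\ca)$ is the complement of their union. We identify an arrangement in $\R^n$ with its complexification, and we use the standard inner products throughout. The hyperplanes through a point $x$ form the \emph{local arrangement} $\ca_x$. One says that $\ca$ is $K(\pi,1)$ if $M(\ca)$ is aspherical. Known examples include:
\begin{enumerate}
\item central simplicial arrangements \cite{Del};
\item real line arrangements that pass Falk's weight test \cite{Falk};
\item affine Coxeter arrangements \cite{PS} (a proof for all Coxeter groups has been announced in \cite{OAI}).
\end{enumerate}

Goldman and Huang \cite{GH} found a criterion in terms of local arrangements. They call a real arrangement \emph{admissible} if at each vertex it is a product of arrangements of types $B_k$, $D_k$ and skewed $A_k$. The last type consists of the hyperplanes $x_i=0$ and $x_i=x_j$, up to sign changes of the coordinates. They prove that an admissible arrangement is $K(\pi,1)$ if $n\le4$ and its chambers are bounded and have finitely many shapes, as happens in the periodic case. For $n\ge5$ their theorem depends on a conjecture of Haettel about Artin groups of type $D_n$, proved for $n\le 4$ in \cite{Hu}.

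We remove the bound on $n$, the conjecture and both finiteness assumptions. We also replace the list of vertex types by a condition in codimension two.

\begin{definition}
A real arrangement is a \emph{Weyl deformation} if each of its hyperplanes is parallel to a mirror of one fixed finite Weyl group. It is \emph{non-obtuse} if the hyperplanes through any codimension two intersection cut $\R^n$ into sectors of angle at most $\pi/2$.
\end{definition}

\begin{thm}\label{thm:weyl}
Every non-obtuse Weyl deformation is $K(\pi,1)$.
\end{thm}

\begin{cor}\label{cor:adm}
Every admissible arrangement that has a vertex is $K(\pi,1)$.
\end{cor}

The angle condition cannot be dropped: three lines bounding an equilateral triangle form a Weyl deformation that is not $K(\pi,1)$ \cite{Hat}.

Theorem~\ref{thm:weyl} rests on a criterion which does not require the hyperplanes to be real or parallel to mirrors. For a linear hyperplane $H$, let $P_H$ be the orthogonal projection onto $H^\perp$. A \emph{reflection} in $H$ is a unitary map of finite order whose fixed set is $H$.

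\begin{definition}\label{def:bal}
A central arrangement $\ca$ is \emph{balanced} if there are weights $c_H\ge0$ such that:
\begin{enumerate}
\item for each codimension two intersection $L$, the operator $K_L=\sum_{H\supseteq L}c_HP_H$ commutes with $P_H$ for all $H\in\ca$ containing $L$;
\item for each $H$ of weight zero, some reflection in $H$ preserves $\ca$ and its weights.
\end{enumerate}
\end{definition}

For positive weights this is the Dunkl condition of Couwenberg, Heckman and Looijenga \cite{CHL}. The skewed $A_k$ arrangement is balanced, with weight $1$ on the hyperplanes $x_i=0$ and weight $0$ on the others.

\begin{thm}\label{thm:bal}
If all local arrangements of an arrangement in $\C^n$ are balanced, then it is $K(\pi,1)$.
\end{thm}

The weights at different points need not be related. In place of the injective Falk complex of \cite{GH}, we use the \emph{ramification} of $\ca$. This is the metric completion of the universal cover of $M(\ca)$, studied by Allcock \cite{All} and by Panov and Petrunin \cite{PP}.

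\begin{thm}\label{thm:cat}
In the situation of Theorem~\ref{thm:bal} the ramification is CAT$(0)$. The ramification of a Weyl deformation is CAT$(0)$ if and only if the arrangement is non-obtuse.
\end{thm}

The second sentence proves, for Weyl deformations, the codimension two criterion conjectured at the end of \cite[\S2]{PP}. We do not prove that conjecture for arbitrary directions, because in rank at least three our argument needs the weights. We also make no claim about injective metrics. For finite Coxeter arrangements the CAT$(0)$ property was conjectured in \cite{All}; see \cite{PP2} for partial progress on braid arrangements.

The passage from local to global follows the plan of \cite{All,PP}, so the work lies in the central case. There we deform the Euclidean metric through the flat cone metrics of \cite{CHL} and show that the unit sphere shrinks. A theorem of Bowditch on short loops \cite{Bow} then carries the CAT$(1)$ property back along the deformation.

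\subsection*{Structure of the article}
Section~\ref{sec:prelim} contains linear algebra and facts about short loops. Section~\ref{sec:ram} reduces Theorem~\ref{thm:bal} to Proposition~\ref{prop:key}. Section~\ref{sec:ex} treats Weyl deformations and gives examples. Section~\ref{sec:central} proves Proposition~\ref{prop:key}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Central arrangements}
Let $\ca$ be a central arrangement in a Hermitian space $V$ of dimension $n$. Hermitian forms are linear in the first variable. Choose unit normals $e_H$ and put $\alpha_H=\langle\cdot,e_H\rangle$, so that $P_H=e_H\alpha_H$. A \emph{flat} is an intersection of hyperplanes of $\ca$.

We call $\ca$ \emph{irreducible} if its normals span $V$ and do not split into two nonempty orthogonal sets. In that case an operator commuting with all $P_H$ is scalar, and a subspace invariant under all $P_H$ is $0$ or $V$. Every central arrangement is the orthogonal product of its irreducible factors and an empty arrangement.

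Suppose $\ca$ is balanced. Then so are its local arrangements and their factors. For a flat $F$ put $K_F=\sum_{H\supseteq F}c_HP_H$. If $H\supseteq F$, then
\begin{equation}\label{eq:K}
K_F=c_HP_H+\sum_{L}(K_L-c_HP_H),
\end{equation}
where $L$ runs over the codimension two flats with $F\subseteq L\subseteq H$. So $K_F$ commutes with $P_H$. Let $\ca_+$ be the set of hyperplanes of positive weight.

\begin{lem}\label{lem:types}
Let $\ca$ be irreducible and balanced. After rescaling the weights, or replacing them by a constant if they all vanish, we have $\sum c_HP_H=1$. Then either $\ca_+$ is irreducible, or $\ca$ has \emph{coordinate type}: in some orthonormal coordinates,
\begin{itemize}
\item $\ca_+$ consists of the hyperplanes $z_i=0$, each of weight $1$;
\item the reflections of Definition~\ref{def:bal}(2) permute these transitively;
\item all other hyperplanes have the form $z_i=\lambda z_j$ with $|\lambda|=1$.
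\end{itemize}
\end{lem}

\begin{proof}
If all weights vanish, constant weights satisfy Definition~\ref{def:bal}(1), since $K_L$ then commutes with a reflection in $H$. By \eqref{eq:K}, $\sum c_HP_H$ is scalar, so we can normalize it.

Suppose $\ca_+$ has several factors $V_i$. For each $i$ some normal $e_H$, necessarily of weight zero, lies neither in $V_i$ nor in $V_i^\perp$. Its reflection $s$ moves $V_i$ to another factor. Hence $V_i\cap H\subseteq V_i\cap sV_i=0$, and $V_i$ is a line. Every normal of weight zero is then proportional to $v-sv$ for a vector $v$ in one of these lines. Transitivity follows from the irreducibility of $\ca$.
\end{proof}

\subsection{Short loops}
A loop in a metric space is \emph{short} if its length is less than $2\pi$. It is \emph{shrinkable} if, for some $\ell<2\pi$, it is null-homotopic through loops of length at most $\ell$. A short loop is \emph{majorized} if there is a $1$-Lipschitz map from a convex region of $\mathbb S^2$, possibly degenerate, that takes the boundary to the loop and preserves arc length on it. Contracting the region to its circumcenter shows that a majorized loop is null-homotopic through loops no longer than itself.

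We use two theorems of Reshetnyak \cite[Chapter 9]{AKP}. Every short loop in a CAT$(1)$ space is majorized. Gluing CAT$(1)$ spaces along isometric complete convex subsets gives a CAT$(1)$ space.

A space is \emph{uniformly locally CAT$(1)$} if, for some $\ep\in(0,\pi/4)$, all closed balls of radius $2\ep$ are CAT$(1)$. The next lemma and its proof are Bowditch's \cite{Bow}. We include the argument because our spaces are not locally compact.

\begin{lem}\label{lem:bow}
In a uniformly locally CAT$(1)$ length space, every shrinkable loop is majorized.
\end{lem}

\begin{proof}
We begin with an observation. Take a majorized geodesic polygon and replace each side by a path of length at most $\ep$. If the new loop is short, it is majorized. Indeed, each side and its replacement form a loop in a CAT$(1)$ ball, so they are majorized by a convex region. Glue these regions to the region of the polygon along the sides. The result is CAT$(1)$, and we majorize its boundary.

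Now let $\gamma$ be null-homotopic through loops of length at most $\ell<2\pi$. Let $\mathcal P$ be the space of geodesic $m$-gons of length at most $\ell$ with sides at most $\ep$. For large $m$, some $p_0\in\mathcal P$ inscribed in $\gamma$ cuts it into arcs of length at most $\ep$ and is joined to a constant polygon by a path in $\mathcal P$.

Let $f\colon\mathcal P\to\mathcal P$ send a polygon to the polygon of its midpoints. This map is continuous and does not increase length. Let $\mathcal Q$ be the open set of polygons having an iterate of length less than $\ep$. By the observation, every polygon in $\mathcal Q$ is majorized.

Let $e(p)$ be the sum of the squared side lengths, so that $e(fp)\le e(p)$. In $\mathbb S^2$, equality holds only for constant polygons and closed geodesics. By compactness there is $\eta>0$ such that $e(fp)\le e(p)-\eta$ for all spherical $m$-gons with sides at most $\ep$ and length in $[\ep/2,\ell]$. The same inequality then holds for majorized polygons of such length. So there is a number $k$ such that $f^kp$ has length at most $\ep/2$ for all $p\in\mathcal Q$. Hence $\mathcal Q$ is also closed, and $p_0\in\mathcal Q$. By the observation, $\gamma$ is majorized.
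\end{proof}

\begin{lem}\label{lem:descent}
Let $g_t$, $0\le t<1$, be Riemannian metrics on a connected manifold $N$ with
\begin{equation}\label{eq:mono}
\Big(\frac{1-t}{1-s}\Big)^2g_s\le g_t\le g_s\qquad(s\le t).
\end{equation}
Assume each completion $Y_t$ is uniformly locally CAT$(1)$. Fix $a$. Suppose that every short geodesic polygon in $(N,g_a)$, after a subdivision and an arbitrarily small move of its vertices, is shrinkable in $Y_t$ for some $t\ge a$. Then $Y_a$ is CAT$(1)$.
\end{lem}

\begin{proof}
By \eqref{eq:mono}, all $Y_t$ have the same underlying space. Let $\gamma$ have length $\ell<2\pi$ in $Y_a$ and be shrinkable in $Y_t$. By Lemma~\ref{lem:bow} it contracts in $Y_t$ through loops of length at most $\ell$. So it is shrinkable in $Y_s$ whenever $a\le s\le t$ and $\ell(1-s)<2\pi(1-t)$. After finitely many such steps, $\gamma$ is majorized in $Y_a$.

Take four cyclically ordered points of $Y_a$ with perimeter less than $2\pi$. There are majorized loops passing arbitrarily near them, with four arcs that are arbitrarily close to minimizing. In the limit we get four points of $\mathbb S^2$ with the same side lengths and with diagonals at least as long. A complete length space with this four-point property is CAT$(1)$ \cite[II.1.11]{BH}.
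\end{proof}

\section{The ramification and its metric}\label{sec:ram}

The \emph{ramification} of a connected Riemannian manifold is the completion of its universal cover. We call the manifold \emph{good} if it is aspherical and its ramification is CAT$(0)$. Products of good manifolds are good.

\begin{lem}\label{lem:local}
Give $M=M(\ca)\subseteq V$ a Riemannian metric whose completion is $V$ with its usual topology, and let $p\colon R\to V$ be the projection from the ramification. Let $O\supseteq M$ be open. Suppose that for each $x\in O$ and all small $\ep$, the set $M_\ep=B(x,\ep)\cap M$ is isometric to the $\ep$-ball about the apex of a good cone $C_x$. Then:
\begin{enumerate}
\item for small $\ep$, $p^{-1}(B(x,\ep))$ is a disjoint union of copies of the $\ep$-ball about the apex in the ramification of $C_x$;
\item the inclusion $\widetilde M\to p^{-1}(O)$ is a weak homotopy equivalence.
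\end{enumerate}
\end{lem}

\begin{proof}
For a small Euclidean ball $B$ about $x$, the composite $B\cap M\to M\to M(\ca_x)$ is a homotopy equivalence. So $\pi_1(B\cap M)$ injects into $\pi_1M$. Choose $\ep'$ and $B$ with $M_{\ep'}\subseteq B\cap M\subseteq M_\ep$. Since $M_{\ep'}\to M_\ep$ is a homotopy equivalence, $\pi_1M_\ep$ injects into $\pi_1M$ too. Thus each component of the preimage of $M_\ep$ in $\widetilde M$ is its universal cover, which gives (1).

The balls in (1) form a basis of $p^{-1}(O)$. They are contractible, and so are their intersections with $\widetilde M$, because $C_x$ is aspherical. A map that is a weak equivalence over each member of a basis is a weak equivalence \cite[Theorem 6]{McC}.
\end{proof}

\begin{prop}\label{prop:global}
If $M(\cb)$ is good for every irreducible factor $\cb$ of every local arrangement of $\ca$, then $M(\ca)$ is good.
\end{prop}

\begin{proof}
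By Lemma~\ref{lem:local}, the ramification is locally CAT$(0)$ and weakly equivalent to $\widetilde M$. It is therefore simply connected, hence CAT$(0)$ and contractible by the Cartan--Hadamard theorem \cite[II.4.1]{BH}. So $\widetilde M$ is contractible.
\end{proof}

For factors of rank two we use the following theorem of Panov and Petrunin.

\begin{thm}[\cite{PP}]\label{thm:PP}
Let $\cb$ be a central arrangement of at least two lines in $\C^2$. Its ramification is CAT$(0)$ if and only if every complex line through $0$ makes an angle at most $\pi/4$ with some line of $\cb$.
\end{thm}

Such a complement is always aspherical, being a $\C^*$-bundle over a punctured sphere. The angle condition says that $\cb\subset\C\mathbb P^1$ lies in no open hemisphere. For real lines it is equivalent to being non-obtuse. It also holds when $\sum c_HP_H=1$, since then $\sum c_H=2$ and $\sum c_H|\alpha_H(z)|^2=|z|^2$.

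The following proposition is proved in Section~\ref{sec:central}.

\begin{prop}\label{prop:key}
If $\ca$ is central, irreducible and balanced, then $M(\ca)$ is good.
\end{prop}

Propositions~\ref{prop:global} and~\ref{prop:key} give Theorem~\ref{thm:bal} and the first sentence of Theorem~\ref{thm:cat}.

\section{Weyl deformations and other examples}\label{sec:ex}

\begin{prop}\label{prop:weyl}
Let $\cb$ be a non-obtuse set of mirrors of a Weyl group. If $\cb$ is irreducible in the span of its normals and has rank at least three, then it is balanced.
\end{prop}

\begin{proof}
We may take the root system to be irreducible and not $G_2$. Write $\cb=\cb_l\sqcup\cb_s$ according to root length. Two mirrors of the same length are orthogonal or meet at angle $\pi/3$. In the second case exactly one more mirror contains their intersection, and it lies in $\cb$ because $\cb$ is non-obtuse. So each of $\cb_l$ and $\cb_s$ is invariant under its own reflections.

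It suffices to show that one of the two sets is also invariant under the reflections of the other. We then give the former weight $1$ and the latter weight $0$. This is trivial in the simply laced types. Otherwise, let $\lambda\in\cb_l$ and $\sigma\in\cb_s$ be non-orthogonal. They meet at angle $\pi/4$, so
\begin{equation}\label{eq:B2}
s_\lambda\sigma\in\cb\quad\text{or}\quad s_\sigma\lambda\in\cb .
\end{equation}

\emph{Types $B$ and $C$.} These have the same mirrors, and we use type $B$. Discard unused coordinates. By irreducibility, and up to sign changes, $\cb_l$ is either $\{x_i=\pm x_j\}$ or $\{x_i=x_j\}$. The first set is invariant under all short reflections. For the second, $s_\sigma\lambda\notin\cb$, so $\cb_s$ is invariant by \eqref{eq:B2}.

\emph{Type $F_4$.} An isometry exchanges long and short mirrors, so their roles are symmetric. Each of $\cb_l,\cb_s$ is a subsystem of $D_4$, hence of type $D_4$, $A_3$, $A_2$ or $kA_1$. If $\cb_l$ has type $D_4$, it is invariant. If $\cb_s$ has type $kA_1$, then $\cb$ lies in a copy of $B_4$. If $\cb_l$ has type $A_2$, it contains no orthogonal pair, so $s_\sigma\lambda\notin\cb$ and $\cb_s$ is invariant.

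Finally, suppose both have type $A_3$. We may assume $\cb_l=\{x_i=\pm x_j: i<j\le3\}$. Some $\sigma\in\cb_s$ has a normal of the form $(\pm1,\pm1,\pm1,\pm1)$. For every such $\sigma$, the mirror $s_\sigma\lambda$ in \eqref{eq:B2} involves $x_4$ and is not in $\cb$. So $\cb_s$ contains the orbit of $\sigma$ under the reflections of $\cb_l$. This orbit consists of four orthogonal mirrors, which is impossible in type $A_3$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:weyl} and~\ref{thm:cat} and of Corollary~\ref{cor:adm}]
In a non-obtuse Weyl deformation, local factors of rank two are good by Theorem~\ref{thm:PP}. The other local factors are balanced, hence good by Proposition~\ref{prop:key}. So Proposition~\ref{prop:global} applies.

Conversely, suppose the ramification is CAT$(0)$. Over a generic point of a codimension two flat it is locally the product of $\C^{n-2}$ and the ramification of a line arrangement, as in the proof of Lemma~\ref{lem:local}. By Theorem~\ref{thm:PP} these lines are non-obtuse.

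If an arrangement has a vertex, then every flat contains one. An admissible arrangement with a vertex is therefore a deformation of type $B_n$, and its sectors have angles $\pi/2$, $\pi/3$ or $\pi/4$.
\end{proof}

\begin{example}
Let $T\subset\R$ be locally finite and invariant under $x\mapsto-x$ and $x\mapsto x+1$. Let $S_1,\dots,S_n$ be arbitrary subsets of $\frac12\Z$. The hyperplanes
\[
x_i\pm x_j\in\Z,\qquad x_i\in T\cup S_i
\]
form a non-obtuse Weyl deformation. Indeed, where $x_i=a$ meets $x_i\pm x_j=k$, the other diagonal is present if $a\in\frac12\Z$, and the other coordinate hyperplane is present if $a\in T$. The arrangement need not be periodic. It is not admissible if $n\ge3$ and some point outside $T$ lies in some, but not all, of the $S_i$.
\end{example}

\begin{example}
Let $\Gamma$ and $\Gamma'$ be discrete groups generated by affine unitary reflections, with $\Gamma'$ normalizing $\Gamma$. Give the mirrors of $\Gamma$ weight $1$ and the remaining mirrors of $\Gamma'$ weight $0$. Then Theorem~\ref{thm:bal} applies to the union of all these mirrors. One instance is the affine arrangement of type $D_4$ together with the hyperplanes $x_4=0$ and $x_1+x_2+x_3=\pm x_4$.
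\end{example}

\section{Central balanced arrangements}\label{sec:central}

Until Section~\ref{sub:link}, all weights are positive, $\sum c_HP_H=1$, and $M=M(\ca)$.

\subsection{The Dunkl connections}
Put $\Omega=\sum c_HP_H\,d\alpha_H/\alpha_H$ and $\nabla^t=d-t\Omega$. At a point $z\in M$ write
\[
u\circ v=\Omega(u)v=\sum_Hc_H\frac{\alpha_H(u)\alpha_H(v)}{\alpha_H(z)}e_H .
\]
This product is commutative with unit $z$. So $\nabla^t$ is torsion free and $\nabla^t_uz=(1-t)u$.

The connection is also flat. Indeed, $\Omega\wedge\Omega=\sum_L\Omega_L\wedge\Omega_L$, where $\Omega_L$ is the part of $\Omega$ coming from a codimension two flat $L$. The operator $\Omega_L(u)$ depends only on the class of $u$ in the plane $V/L$, and it commutes with $\Omega_L(z)=K_L$. Hence $\Omega_L\wedge\Omega_L=0$.

For $x\in V$, define $\Omega_x$, $\nabla^t_x$ and $K_x$ using only the hyperplanes through $x$. Note that $0\le K_x\le1$. The following local description goes back to \cite{CHL}; see also \cite{dBP1}. We need its dependence on $t$.

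\begin{lem}\label{lem:chart}
Let $x\in V$ and $0\le t<1$.
\begin{enumerate}
\item Near $x$ there is a unique holomorphic $GL(V)$-valued function $U=U_t$ with $U(x)=1$ and $\nabla^t\circ U=U\circ\nabla^t_x$. It is analytic in $(t,z)$, and it commutes with $P_H$ along each $H\ni x$.
\item There is a biholomorphism $\phi_t$ near $x$, tangent to the identity at $x$, which preserves each $H\ni x$ and carries $\nabla^t$ to $\nabla^t_x$. It is continuous in $(t,z)$, and it commutes with the unitary symmetries of the weighted arrangement that fix $x$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We must make $\Theta=dU-t(\Omega U-U\Omega_x)$ vanish. Let $\mathcal D=z-x$ be the Euler field at $x$. Then $\Omega_x(\mathcal D)=K_x$, and $\Omega(\mathcal D)$ is holomorphic with value $K_x$ at $x$. For $m\ge1$ the operator $m-t\operatorname{ad}K_x$ has an inverse of norm at most $1/(m-|t|)$. So the equation $\Theta(\mathcal D)=0$ has a unique power series solution with $U(x)=1$. By the method of majorants it converges, locally uniformly for complex $t$ with $|t|<1$.

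Flatness gives $d\Theta=t(\Omega\wedge\Theta+\Theta\wedge\Omega_x)$. Contract with $\mathcal D$. The lowest homogeneous term $\Theta_m$ of $\Theta$ has degree $m\ge1$ and satisfies $m\Theta_m=t[K_x,\Theta_m]$. Hence $\Theta=0$. Since $dU$ has no poles, $[P_H,U]=0$ on $H$ when $t\neq0$, while $U_0=1$.

(2) Take $\phi_0=\mathrm{id}$, and let $t>0$. The vector field $Ux$ is parallel. So
\[
X=U(1-tK_x)U^{-1}\,\frac{z-Ux}{1-t}
\]
vanishes at $x$, and $\nabla^tX=U(1-tK_x)U^{-1}$ is parallel and holomorphic. The first property says that the flow of $X$ preserves $\nabla^t$. The second implies that $\alpha_H(X)/\alpha_H$ is holomorphic for each $H\ni x$, so the flow preserves $H$. Let $b_H$ be the value of this quotient at $x$.

The linear part $B$ of $X$ satisfies $\alpha_HB=b_H\alpha_H$ and $B-1=t\sum_{H\ni x}c_H(b_H-1)P_H$. Hence
\[
\max|b_H-1|\le\|B-1\|\le t\max|b_H-1|,
\]
and $B=1$. Let $F_\tau$ be the flow of $-X$, and take Poincar\'e's linearizing map $\phi_t=x+\lim_{\tau\to\infty}e^\tau(F_\tau-x)$. It has the stated properties, because the dilates of $\nabla^t$ about $x$ converge to $\nabla^t_x$.
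\end{proof}

Write $V=V_0\oplus V_1\oplus\dots\oplus V_k$, where $V_0=\ker K_x$ and the other $V_i$ are the irreducible factors of $\ca_x$. On $V_i$ the operator $K_x$ is a scalar $\kappa_i\in(0,1]$. There $\nabla_x^t$ is the connection with normalized weights $c_H/\kappa_i$ and parameter $t\kappa_i$. If $\ca$ is irreducible and $x\ne0$, then $\kappa_i<1$, since otherwise all normals outside $V_i$ would be orthogonal to $V_i$.

Let $0<t<1$. Rotating the component in $V_i$ by $e^{i\theta}$ gives a loop whose monodromy is $e^{2\pi it\kappa_i}\ne1$ on $V_i$ and $1$ on the other summands. Therefore
\begin{equation}\label{eq:split}
\parbox{0.82\textwidth}{a $\nabla^t_x$-parallel Hermitian form is the orthogonal product of a constant form on $V_0$ and parallel forms on the factors $V_i$.}
\end{equation}
In particular, near a point lying on only one hyperplane $H$, a positive definite $\nabla^t$-parallel form can be written as
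\begin{equation}\label{eq:codim1}
h=k(U^{-1}\cdot,U^{-1}\cdot),\qquad k=\lambda|\alpha_H(z)|^{-2tc_H}|d\alpha_H|^2+k^0,
\end{equation}
with $\lambda>0$ and $k^0$ a constant positive form on $H$.

\subsection{Parallel Hermitian forms}
From now until Section~\ref{sub:link}, $\ca$ is irreducible. We call it \emph{unitary} if $\nabla^t$ has a nonzero parallel Hermitian form for all small $t>0$. This holds for $n=1$, with the form $|z|^{-2t}|dz|^2$. It can fail for $n=2$ \cite{dBP2}. For $n\ge3$ we deduce it from a rigidity lemma. The sum of squares in its proof is a relative of the quadratic form studied in \cite{dBP3}.

\begin{lem}\label{lem:rigid}
Let $n\ge3$. Suppose the operators $Q_H$ satisfy $Q_H=P_HQ_H+Q_HP_H$ and $\sum c_HQ_H=0$, and that
\begin{equation}\label{eq:lin}
\Big[\sum_{H'\supseteq L}c_{H'}Q_{H'},\,P_H\Big]+[K_L,Q_H]=0
\end{equation}
for all codimension two flats $L\subseteq H$. Then there is an operator $X$ with $Q_H=[X,P_H]$ for all $H$.
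\end{lem}

\begin{proof}
The first condition says that $Q_H=a_H\alpha_H+(a'_H\alpha_H)^*$ with $a_H,a'_H\in H$. The families $[X,P_H]$ satisfy all the conditions. So we may assume that $(Q_H)$ is orthogonal to them, for the Hilbert--Schmidt product weighted by $c_H$. This means $\sum c_H[Q_H,P_H]=0$, and hence $\sum c_Ha_H\alpha_H=0$. We show that $a_H=0$. Taking adjoints then gives $a'_H=0$.

Call a codimension two flat \emph{double} if it lies in just two hyperplanes. These are then orthogonal. For any other $L$ we have $K_L=\kappa_L\pi_L$, where $\pi_L$ is the projection onto $L^\perp$. Put $\pi'_L=1-\pi_L$ and $T_L=\sum_{H\supseteq L}c_Ha_H\alpha_H$. Applying \eqref{eq:lin} to $e_H$ gives $\pi'_LT_Le_H=\kappa_L\pi'_La_H$. Therefore
\[
\|\pi'_LT_L\|^2=\kappa_L\sum_{H\supseteq L}c_H|\pi'_La_H|^2 .
\]
Let $\sum'$ denote a sum over the flats that are not double. Expanding $\|\sum c_Ha_H\alpha_H\|^2$ gives
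\[
0=\sideset{}{'}\sum_L\|\pi_LT_L\|^2+\sum_Hc_H\Big(c_H|a_H|^2+\sideset{}{'}\sum_{L\subseteq H}\big((\kappa_L-c_H)|a_H|^2-\kappa_L|\pi_La_H|^2\big)\Big).
\]
Evaluate \eqref{eq:K} for $F=0$ on $e_H$ and on $a_H$. The first evaluation gives $c_H+\sum'(\kappa_L-c_H)=1$. The second then shows that the large bracket is the sum of $\langle K_La_H,a_H\rangle$ over the double flats $L\subseteq H$. So all terms are nonnegative, and they vanish.

Thus $a_H\in L$ when $L\subseteq H$ is double, and $\pi_LT_L=0$ otherwise. Using an area form on $L^\perp$, the last equation becomes a linear relation among the squares $\alpha_H^2$. The coefficient of $\alpha_H^2$ is nonzero exactly when $a_H\notin L$. Any three of these squares are independent. So:

$(*)$ \emph{For each $L$, the number of $H\supseteq L$ with $a_H\notin L$ is zero or at least four.}

Suppose it is nonzero for some $L$. By irreducibility there is $H'\not\supseteq L$ whose normal is not orthogonal to $L^\perp$. Put $F=L\cap H'$. The hyperplanes $H\supseteq F$ with $a_H\notin F$ form a set $\cb$ of $d\ge4$ lines in $\mathbb P(V/F)$, each with a marked point $[a_H]$. Let $t_j$ count the points on exactly $j$ lines of $\cb$. By $(*)$, a point on exactly two or three of these lines is the marked point of each. So $2t_2+3t_3\le d$.

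Hirzebruch's inequality \cite{Hir} states that $t_2+t_3\ge d$ if $t_d=t_{d-1}=0$. If $t_{d-1}\neq0$, then $t_2=d-1$. Both cases are impossible, so all lines of $\cb$ pass through the point $L$.

By $(*)$, any hyperplane containing $F$ but not $L$ meets each line of $\cb$ in its marked point. So $H'$ is the only such hyperplane. Then $H\cap H'$ is double for every $H\supseteq L$, which contradicts the choice of $H'$. Hence $a_H$ lies in every hyperplane, and $a_H=0$.
\end{proof}

\begin{prop}\label{prop:unitary}
If $n\ge3$, then $\ca$ is unitary.
\end{prop}

\begin{proof}
View the monodromy $\rho(\gamma)=1+t\oint_\gamma\Omega+\cdots$ as a representation over $\C[[t]]$. Put $\rho'=(\rho^*)^{-1}$, with adjoints taken coefficientwise. The periods of $\Omega$ are skew-Hermitian, so $\rho'\equiv\rho$ modulo $t^2$.

Suppose that $k\ge1$ and that, after conjugating $\rho$ by a series with constant term $1$, we have $\rho'-\rho=t^{k+1}D+O(t^{k+2})$. Then $D$ is a homomorphism $H_1(M)\to\operatorname{End}V$. For a meridian $\gamma_H$, write $D(\gamma_H)=2\pi ic_HQ_H$. We check the hypotheses of Lemma~\ref{lem:rigid}.
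\begin{itemize}
\item By Lemma~\ref{lem:chart}(1), $(\gamma_H-1)/(e^{2\pi itc_H}-1)$ acts as an idempotent in both representations. The two idempotents begin with $P_H$ and differ by $t^kQ_H+\cdots$. So $Q_H=P_HQ_H+Q_HP_H$.
\item The loop $e^{i\theta}z$ is homologous to $\sum\gamma_H$ and acts as $e^{2\pi it}$ in both. So $\sum c_HQ_H=0$.
\item The local fundamental group at a generic point of $L$ has a central element homologous to $\sum_{H\supseteq L}\gamma_H$. It commutes with the local meridians, and comparing coefficients of $t^{k+2}$ gives \eqref{eq:lin}.
\end{itemize}
Hence $Q_H=[X,P_H]$, and conjugation by $1+t^kX$ makes $\rho$ agree with $\rho'$ modulo $t^{k+2}$.

By induction, the linear system $\rho(\gamma)^*B\rho(\gamma)=B$ has a nonzero formal solution. Its coefficients are analytic in $t\in\R$, so its maximal minors vanish identically. It therefore has a nonzero solution for every real $t$. The solution space is closed under adjoints, so it contains a nonzero Hermitian matrix.
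\end{proof}

\subsection{The main inequality}

\begin{prop}\label{prop:ineq}
Let $0<t<1$, and let $h$ be a positive definite $\nabla^t$-parallel form. Then at every $z\in M$ and for every $v\in V$,
\begin{equation}\label{eq:ineq}
|h(v\circ v,z)|\le h(v,v).
\end{equation}
\end{prop}

\begin{proof}
For $n=1$ this is an equality. Let $n\ge2$, so that all $c_H<1$. By continuity we may assume that $v\in M$ and that the line $z(\zeta)=z+\zeta v$ meets the hyperplanes at distinct points $\zeta_H$. Along this line put
\[
w=h(v,v),\qquad b=h(v\circ v,z(\zeta)),\qquad G=h(v,z(\zeta)).
\]
Then $\partial G=-tb$ and $\bar\partial G=(1-t)w$.

Let $\tau=\zeta-\zeta_H$. By \eqref{eq:codim1}, near $\zeta_H$ the form $h$ is bounded below, and $G=\bar\tau|\tau|^{-2tc_H}G_1+G_2$ with $G_1,G_2$ smooth. So $w=O(|\tau|^{-2tc_H})$ and $G\in W^{1,1}_{\mathrm{loc}}$. In the sense of distributions on $\C$,
\begin{equation}\label{eq:dist}
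(1-t)\partial w=-t\,\bar\partial b .
\end{equation}
Since $h$ is parallel, $h_{\lambda z}=|\lambda|^{-2t}h_z$. So near $\zeta=\infty$ the form $|\zeta|^{2t}h$ is bounded above and below, and both $w$ and $b$ are $O(|\zeta|^{-2t})$.

We use the operator
\[
\Lambda f(\zeta_0)=\mathrm{p.v.}\int_\C\frac{f(\zeta_0)-f(\zeta)}{|\zeta-\zeta_0|^{4-2t}}\,dA .
\]
It is a positive multiple of $(-\Delta)^{1-t}$, and a positive multiple of $|\zeta|^{-2t}$ is a fundamental solution \cite[Chapter I]{Lan}.

\smallskip\noindent\emph{Step 1: $\nu=\Lambda w$ is nonnegative away from the $\zeta_H$.}
We may take $\zeta_0=0$. On the trivial bundle with fiber $V$ over $\Sigma=\C^*\setminus\{\zeta_H\}$, the flat connection $D=\nabla^t+t\,d\zeta/\zeta$ preserves the metric $\|\cdot\|^2=|\zeta|^{2t}h$. For a square integrable form $\eta=a\,d\zeta+a'd\bar\zeta$ put
\[
I(\eta)=\int_\Sigma\big(\|a\|^2-\|a'\|^2\big)\,dA .
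\]

We claim that $I(\eta)\le0$ if $\eta$ is smooth and $D\eta=0$. By Stokes' theorem, $I(\eta-D\psi)=I(\eta)$ for smooth sections $\psi$ of compact support. So it suffices that the $(1,0)$-parts of the forms $D\psi$ be dense in $L^2$. A section orthogonal to all of them is a holomorphic function $a\colon\Sigma\to V$ with $\int\|a\|^2<\infty$. It extends over each $\zeta_H$, has at most a simple pole at $0$, and is $O(\zeta^{-2})$ at infinity. So $a=0$, which proves the claim.

Let $\omega=\zeta^{-2}v\,d\zeta$. In a $\nabla^t$-parallel orthonormal frame near $0$, write $v=\sum_{j\ge0}v_j\zeta^j$. Then $\omega=DF$ with $F=\sum v_j\zeta^{j-1}/(j-1+t)$. Take a cutoff $\chi$ of small support, equal to $1$ near $0$, and put $\eta=\omega-D(\chi F)$. This form is closed and square integrable. For small $\ep$, Stokes' theorem gives
\[
I(\eta)=\int_{|\zeta|>\ep}\frac{w\,dA}{|\zeta|^{4-2t}}+\pi\sum_{j\ge0}\frac{|v_j|^2\ep^{2(j-1+t)}}{j-1+t}.
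\]
The term with $j=0$ equals $-w(0)\int_{|\zeta|>\ep}|\zeta|^{2t-4}dA$, and the rest of the sum tends to $0$ with $\ep$. So $\nu(0)=-I(\eta)\ge0$.

\smallskip\noindent\emph{Step 2: $w=|\zeta|^{-2t}*C_0\nu$ for a constant $C_0>0$.}
We have $\int w\Lambda\psi=\int\nu\psi$ for test functions $\psi$ supported away from the $\zeta_H$. Let $\psi_r$ be supported in the disc of radius $r$ about a point $\zeta_1$, with derivatives of order $j\le2$ of size $O(r^{-j})$. Then $|\Lambda\psi_r|\le Cr^2(r+|\zeta-\zeta_1|)^{2t-4}$. Consequently $\int w\Lambda\psi_r$ is $O(r^{2t(1-c_H)})$ as $r\to0$ with $\zeta_1=\zeta_H$, and it is $O(1)$ as $r\to\infty$.

Using such cutoffs and $\nu\ge0$, we find that $\nu\in L^1(\C)$ and that $\int w\Lambda\psi=\int\nu\psi$ for all Schwartz functions $\psi$. The Fourier transform of $w-|\zeta|^{-2t}*C_0\nu$ is therefore supported at $0$. So this function is a polynomial. It lies in $L^1+L^p$ for $1/t<p<\infty$, so it vanishes.

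\smallskip\noindent\emph{Step 3.}
Put $b'=(|\zeta|^{-2t}\bar\zeta/\zeta)*C_0\nu$. Then $|b'|\le w$ almost everywhere. The $\partial$- and $\bar\partial$-derivatives of $\bar\zeta|\zeta|^{-2t}$ are $-t|\zeta|^{-2t}\bar\zeta/\zeta$ and $(1-t)|\zeta|^{-2t}$, so $b'$ also satisfies \eqref{eq:dist}. Hence $b-b'$ is an entire function that tends to $0$ at infinity. Thus $|b|=|b'|\le w$.
\end{proof}

The positivity statement in the next corollary is due to \cite{CHL}. It also follows quickly from the inequality.

\begin{cor}\label{cor:family}
If $\ca$ is unitary, there is an analytic family of nonzero $\nabla^t$-parallel forms $h_t$, $t\in[0,1]$, with $h_0=\langle\cdot,\cdot\rangle$ and $h_t>0$ for $t<1$. For $0<t<1$, every positive definite parallel form is a multiple of $h_t$.
\end{cor}

\begin{proof}
Parallel forms are the solutions of a real linear system that depends analytically on $t\in\R$. Cramer's rule gives an analytic solution which is not identically zero. After division by a polynomial, it vanishes nowhere on $[0,1]$. To first order at $t=0$, the system says that the matrix of $h_0$ commutes with all $P_H$. So it is scalar, and we normalize it.

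Let $0<t<1$, and let $h\ge0$ be a nonzero parallel form satisfying \eqref{eq:ineq}. We claim that its kernel $N$, a parallel subbundle, is zero. Let $v$ be a local holomorphic section of $N$ and let $u$ be constant. Applying \eqref{eq:ineq} to $u+\lambda v$ for large $\lambda$ gives $h(u\circ v,z)=0$. Applying $\bar\partial$ to this identity gives $u\circ v\in N$. So $N$ is invariant under $\Omega$ and under $d$. It is therefore a constant subspace invariant under all $P_H$, and $N=0$.

Apply the claim at the first $t$ where $h_t$ would degenerate. For uniqueness, given a parallel $h'>0$, apply it to $h'-\lambda h_t$ with the largest $\lambda$ that leaves this form nonnegative.
\end{proof}

\subsection{A contracting flow}
Assume that $\ca$ is unitary. The field $E=z/(1-t)$ satisfies $\nabla^tE=\mathrm{Id}$. So $(M,h_t)$ is a Riemannian cone with radius function $r_t=h_t(E,E)^{1/2}$. Let $S$ be the intersection of $M$ with the Euclidean unit sphere.

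\begin{prop}\label{prop:flow}
For $0\le t<1$, the completion of $(M,h_t)$ is $V$. There are diffeomorphisms $\varphi_t$ of $M$ with $r_t\circ\varphi_t=r_0$ such that:
\begin{enumerate}
\item the metrics $g_t=\varphi_t^*h_t$ satisfy \eqref{eq:mono};
\item as $t\to1$, $g_t\to0$ on $T_zS$ for almost every $z\in S$;
\item each reflection preserving the weighted arrangement preserves $h_t$ and commutes with $\varphi_t$.
\end{enumerate}
\end{prop}

For $n=1$, take $\varphi_t$ to preserve rays. Then $g_t=dr^2+(1-t)^2r^2d\theta^2$. For $n\ge2$ we argue by induction. Let $\delta_t$ be the $h_t$-distance to the union of the hyperplanes. We include two more statements in the induction:
\begin{itemize}
\item $r_t(z)$ is continuous on $[0,1)\times V$ and vanishes only at $z=0$;
\item $\delta_t<r_t$ on $M$ when $n\ge2$.
\end{itemize}

\begin{proof}[Proof of everything except {\rm(2)}]
\emph{Step 1: the local geometry.}
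Let $x\ne0$. By Lemma~\ref{lem:chart} and \eqref{eq:split}, the factors $V_i$ of $\ca_x$ are unitary. By Corollary~\ref{cor:family}, in the coordinates $u=\phi_t(z)-x$ we have
\begin{equation}\label{eq:product}
h_t=k^0_t\oplus\bigoplus_{i\ge1}\lambda_i(t)\,h^i_{t\kappa_i}.
\end{equation}
Here $h^i$ is the family of the $i$th factor, and the constant form $k_t^0$ and the numbers $\lambda_i>0$ are continuous in $t$.

The holomorphic field $E-(1-tK_x)^{-1}u$ is parallel and single valued. For $t>0$ the monodromy forces it to lie in $V_0$, so it is the constant $x/(1-t)$. Writing $r^i$ for the radius function of $h^i_{t\kappa_i}$, we get
\begin{equation}\label{eq:radius}
r_t^2=\Big\|u_0+\frac{x}{1-t}\Big\|_{k^0_t}^2+\sum\lambda_i\,r^i(u_i)^2 .
\end{equation}
Together with homogeneity, this proves the statement on $r_t$. The distance to the center of the chart is
\[
\varrho=\Big(\|u_0\|_{k_t^0}^2+\sum\lambda_i\,r^i(u_i)^2\Big)^{1/2}.
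\]
It is continuous in $(t,z)$ and vanishes only at $x$. Since $r_t$ is proper, the completion is $V$. Moreover $\delta_t(z)\to0$ as $z$ approaches a hyperplane, locally uniformly in $t$.

\smallskip\noindent\emph{Step 2: the vector field.}
A dot denotes $\partial/\partial t$. Define $A$ by $\dot h(u,v)=h(Au,v)$, and put
\[
\xi=-\frac{Az}{2(1-t)}-\frac{z}{(1-t)^2},\qquad\beta(u,v)=h(u\circ v,z).
\]
Differentiating $\nabla^th_t=0$ gives $(\nabla_u\dot h)(X,Y)=-h(u\circ X,Y)-h(X,u\circ Y)$. Hence
\[
h(\nabla_u(Az),u)=-h(u,u)-\overline{\beta(u,u)}+(1-t)\dot h(u,u).
\]
Since $(L_\xi h)(u,u)=2\re h(\nabla_u\xi,u)$, we obtain
\begin{equation}\label{eq:strain}
(\dot h+L_\xi h)(u,u)=-\frac{h(u,u)-\re\beta(u,u)}{1-t}.
\end{equation}
By \eqref{eq:ineq}, the right side lies between $-2h(u,u)/(1-t)$ and $0$. So the flow of the time dependent field $\xi$ satisfies (1) wherever it is defined. It also preserves $r_t$, because
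\[
\xi(r_t^2)=\frac{2\re h(\xi,z)}{1-t}=-\frac{\dot h(z,z)}{(1-t)^2}-\frac{2h(z,z)}{(1-t)^3}=-\frac{\partial r_t^2}{\partial t}.
\]
A symmetry of finite order preserves $h_t$ by Corollary~\ref{cor:family}, so it preserves $\xi$. It remains to show that the flow exists for all $t\in[0,1)$.

\smallskip\noindent\emph{Step 3: generic points of a hyperplane.}
Use \eqref{eq:codim1}, and write $\alpha=\alpha_H(z)$ and $B=U^{-1}\dot U$. In matrix notation,
\[
A=U(k^{-1}\dot k-B-k^{-1}B^*k)U^{-1}.
\]
With respect to $V=H^\perp\oplus H$, the off-diagonal blocks of $U$ and $B$ are $O(|\alpha|)$. So is the first component of $U^{-1}z$. The two blocks of $k^{-1}\dot k$ are $O(\log(1/|\alpha|))$ and $O(1)$. The only block of $k^{-1}B^*k$ that needs care maps $H^\perp$ to $H$ and is $O(|\alpha|^{1-2tc_H})$. It contributes $O(|\alpha|^{2-2tc_H})$, which is bounded. So, locally uniformly in $t$,
\[
|\xi|\le C,\qquad|\alpha_H(\xi)|\le C|\alpha|\log(1/|\alpha|).
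\]
Thus $\log\log(1/|\alpha|)$ has bounded derivative along the flow. Near such a point the flow exists for a uniform time, and it carries paths tending to $H$ to paths tending to $H$.

\smallskip\noindent\emph{Step 4: completeness.}
The number $\delta_t(z)$ is the radius of the largest open ball on which $\exp_z$ is defined. So it is lower semicontinuous in $(t,z)$. It is realized by a geodesic $\gamma$ from $z$ to a point $x$ on a hyperplane.

We claim that $x=0$ or that $x$ lies on only one hyperplane. Let $x\neq0$. At points of $\gamma$ near $x$ we have $\delta_t=\varrho$. By \eqref{eq:product} we also have $\delta_t^2\le\lambda_i(r^i)^2$ for each $i$, and by induction this is strict if $\dim V_i\ge2$. So there is just one factor, and it has dimension one.

Let $\delta(t)$ be the value of $\delta_t$ along a trajectory. For $t'$ close to $t$,
\[
\delta(t')\le\delta(t)\ \text{ if }t'>t,\qquad\delta(t')\le\frac{1-t'}{1-t}\,\delta(t)\ \text{ if }t'<t.
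\]
If $x=0$, this holds because $\delta(t)=r_t$ and $r_t$ is constant along the trajectory. Otherwise we move $\gamma$ by the flow, using Step 3 and \eqref{eq:strain}. With lower semicontinuity, these inequalities show that $\delta$ is continuous, that $\delta$ is nonincreasing, and that $\delta/(1-t)$ is nondecreasing.

By Step 1, over any compact interval in $[0,1)$ each trajectory stays in a compact subset of $M$, in both time directions. So the flow gives diffeomorphisms $\varphi_t$. Finally, $\delta_t\circ\varphi_t\le\delta_0<r_0$.
\end{proof}

\begin{proof}[Proof of {\rm(2)}]
The real quadratic form $\re\beta$ has trace zero. By \eqref{eq:strain}, the volume form of $g_t$ is $(1-t)^n$ times that of $g_0$. Let $\mu_t$ be the probability measure on $S$ obtained by radial projection of the $h_t$-volume of $\{r_t\le1\}$. Since $A_{\lambda z}=A_z-\log|\lambda|^2$, the flow maps rays to rays. So it carries $\mu_0$ to $\mu_t$.

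Put $\Phi_t=h_t(z,z)$, $m_t=\sup_S\Phi_t$ and $\Pi=\prod|\alpha_H|^{c_H}$. Taking the trace of the connection gives $\det h_t=d_t\Pi^{-2t}$, with $d_t$ bounded on $[0,1]$. Note that $\sum c_H=n$. Integrating along rays, we find that $\mu_t$ has density proportional to $f_t=\Pi^{-2t}(\Phi_t/m_t)^{-n}\ge1$, and that
\begin{equation}\label{eq:vol}
d_t(1-t)^{n-1}m_t^{-n}\int_Sf_t\quad\text{is independent of }t .
\end{equation}

\smallskip\noindent\emph{Step 1: for some $p>1$, $f_t$ stays bounded in $L^p(S)$ as $t\to1$.}
Let $\kappa<1$ bound the eigenvalues of $K_F$ for all flats $F\ne0$. At a point of $S$, order the $\alpha_H$ by increasing modulus, and extract a basis $\alpha_1,\dots,\alpha_n$ greedily. For $j<n$, the forms in the span of $\alpha_1,\dots,\alpha_j$ have total weight at most $\kappa j$. Also $|\alpha_n|$ is bounded below. Summation by parts gives $\Pi^{-2}\le C\prod_{j<n}|\alpha_j|^{-2\kappa}$. So $\Pi^{-2}\in L^q(S)$ for $q<1/\kappa$.

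The function $\psi_t=(1-t)^{-1}\log(\Phi_t/m_t)$ is plurisubharmonic on $M$, because $z$ is a holomorphic section of a flat unitary bundle. It extends to $V$, satisfies $\psi_t(\lambda z)=\psi_t(z)+\log|\lambda|^2$, and has supremum $0$ on $S$. For all such functions, $\int_Se^{-a\psi}\le C$, with $a,C>0$ depending only on $n$; see \cite[Theorem 4.4.5]{Hor} and \cite[Proposition 2.1]{Tian}. H\"older's inequality completes the step. In particular, given $\ep>0$, one compact subset of $S$ has $\mu_t$-measure at least $1-\ep$ for all $t$ near $1$.

\smallskip\noindent\emph{Step 2: on compact subsets of $S$, $|\beta(v,v)|\le C(1-t)h_t(v,v)$ whenever $h_t(v,z)=0$.}
By \eqref{eq:vol}, $m_t^n$ is comparable to $d_t(1-t)^{n-1}$. So $\Phi_1=0$. Since $h_1\ge0$, we get $h_1(\cdot,z)=0$, and hence $h_t(\cdot,z)=O(1-t)$.

The bound on $\psi_t$ also gives $\Phi_t/m_t=1+O(1-t)$ in $L^1_{\mathrm{loc}}$. As $\partial\bar\partial\Phi_t=(1-t)^2h_t$ and $h_1\ne0$, it follows that $m_t\ge c(1-t)$ for some $c>0$. Therefore $d_t\ge c'(1-t)$.

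Let $h'$ be the restriction of $h_t$ to the Euclidean orthogonal complement of $z$. From $\det h_t\le\Phi_t\det h'$ we see that $\Phi_t$ is comparable to $1-t$ and that $h'$ is uniformly positive. Write $v=u-h_t(u,z)z/\Phi_t$ with $u$ in this complement. Then
\begin{align*}
h_t(v,v)&=h'(u,u)+O(1-t)|u|^2,\\
\beta(v,v)&=h_t(u\circ u,z)-h_t(u,z)^2/\Phi_t=O(1-t)|u|^2 .
\end{align*}

\smallskip\noindent\emph{Step 3.}
The tangent space of $\{r_t=1\}$ is spanned by $iz$ and the vectors $v$ of Step 2. We have $\beta(iz,v)=0$ and $\beta(iz,iz)=-h_t(z,z)$. Let $J_t\subseteq S$ be the set where $\dot g_t\le-g_t/(2-2t)$ on $TS$. By \eqref{eq:strain} and the first two steps, $\mu_0(J_t)\to1$.

Hence $\int_0^1\mu_0(Z\cap J_t)\,dt/(1-t)=\infty$ for every set $Z$ of positive measure. By Fubini's theorem, $\int_0^1\mathbf 1_{J_t}(z)\,dt/(1-t)=\infty$ for almost every $z$. At these points $g_t\to0$.
\end{proof}

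\subsection{The link is CAT(1)}\label{sub:link}
We now allow zero weights again. Let $\ca$ be irreducible and balanced, normalized as in Lemma~\ref{lem:types}. We consider two cases.
\begin{enumerate}
\item[(a)] $\ca_+$ is irreducible and unitary. Take $h_t$ and $g_t$ from Proposition~\ref{prop:flow} for $\ca_+$. By part (3), $\varphi_t$ preserves $M(\ca)$.
\item[(b)] $\ca$ has coordinate type. Take $h_t=\sum|z_j|^{-2t}|dz_j|^2$. The coordinates $r_j=|z_j|^{1-t}/(1-t)$ and $\theta_j=\arg z_j$ preserve $M(\ca)$ and turn $h_t$ into $g_t=\sum dr_j^2+(1-t)^2r_j^2d\theta_j^2$.
\end{enumerate}

\begin{thm}\label{thm:link}
In both cases $(M(\ca),h_t)$ is good for all $t\in[0,1)$.
\end{thm}

At $t=0$ this gives Proposition~\ref{prop:key} for $n\ne2$, by Lemma~\ref{lem:types} and Proposition~\ref{prop:unitary}. The case $n=2$ of that proposition follows from Theorem~\ref{thm:PP}.

\begin{proof}
We use induction on $n$, so Proposition~\ref{prop:key} is available in lower dimensions. Let $N$ be the universal cover of the intersection of $M(\ca)$ with the unit sphere, and let $Y_t$ be the completion of $(N,g_t)$. The ramification is the Euclidean cone over $Y_t$. By Berestovskii's theorem \cite[II.3.14]{BH}, it is CAT$(0)$ exactly when $Y_t$ is CAT$(1)$. For $n=1$ we have $Y_t=\R$, so let $n\ge2$.

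\smallskip\noindent\emph{Step 1: the local models are good.}
Let $x\ne0$. For $t=0$ we apply Proposition~\ref{prop:key} to the factors of $\ca_x$. For $t>0$ we use the chart $\phi_t$ of $\ca_+$. It commutes with the reflections that fix $x$, so it preserves the hyperplanes of weight zero through $x$. In this chart the metric has the form \eqref{eq:product}, and it is invariant under those reflections.

Consider an irreducible factor of $\ca_x$. If all its weights vanish, it lies in $V_0$. The matrix of $k^0_t$ commutes with the corresponding projections $P_H$. So the factor splits off and carries a multiple of the Euclidean metric, and it is good by Proposition~\ref{prop:key}. Otherwise, by Lemma~\ref{lem:types}, the factor is a single $V_i$ or a sum of lines $V_i$ that are permuted transitively. In the second case their constants $\lambda_i$ agree. So the factor is a rescaled instance of (a) or (b), and it is good by induction.

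Lemma~\ref{lem:local}, with $O=V\setminus\{0\}$, now shows that $N\to Y_t$ is a weak homotopy equivalence. By \eqref{eq:radius}, $r_t$ is the distance from another apex of the model cone, namely $u=-x/(1-t)$. So over each chart, $Y_t$ agrees with an open subset of the link of a CAT$(0)$ cone. Finitely many charts cover the compact set $\{r_t=1\}\subset V$. Hence $Y_t$ is uniformly locally CAT$(1)$.

\smallskip\noindent\emph{Step 2: shrinking loops in case {\rm(a)}.}
Fix $a$. For almost every pair of nearby points of $N$, the $g_a$-geodesic between them has $g_t$-length tending to $0$. This follows from Proposition~\ref{prop:flow}(2), Fubini's theorem and dominated convergence.

Fill a short geodesic polygon by a triangulated disc in $N$ with geodesic edges, each triangle lying in a convex $g_a$-ball of radius less than $1/10$. After an arbitrarily small move of the vertices, the total $g_t$-length $\ell_t$ of the edges tends to $0$. Contract the boundary across one triangle at a time. Each loop in this homotopy has $g_t$-length at most $2\ell_t+1$. So the boundary is shrinkable for $t$ near $1$.

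The same generic segments show that the $g_t$-distance tends to $0$ on a dense set of pairs. By monotonicity, the diameter of each compact subset of $N$ tends to $0$.

\smallskip\noindent\emph{Step 3: shrinking loops in case {\rm(b)}.}
Here $g_t$ converges, uniformly on compact sets, to the degenerate metric $\bar g=\sum dr_j^2$. For $0<s\le1$, let $\sigma_s$ keep the angles $\theta_j$ and move $r=(r_j)$ along the spherical geodesic towards $(1,\dots,1)/\sqrt n$, multiplying its distance from that point by $s$. This preserves both the equalities and the inequalities among the $r_j$. So $\sigma_s$ preserves $M(\ca)$ and lifts to a homotopy of $N$. It does not increase $\bar g$-length, and its Lipschitz constant for $\bar g$ tends to $0$ with $s$.

Let $\gamma$ be a short polygon, with any Lipschitz null-homotopy in $N$. Deform $\gamma$ to $\sigma_s\gamma$, and then follow the image of the null-homotopy under $\sigma_s$. For small $s$, the $\bar g$-lengths of these loops are bounded by a constant less than $2\pi$. So $\gamma$ is shrinkable in $Y_t$ for $t$ near $1$. In the same way, any compact subset of $N$ can be deformed to one of small diameter in some $Y_t$.

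\smallskip\noindent\emph{Step 4: conclusion.}
In both cases, Lemma~\ref{lem:descent} shows that every $Y_t$ is CAT$(1)$. Every map from a sphere to $N$ is homotopic to one whose image has small diameter in some $Y_t$. It is then null-homotopic in $Y_t$, because small balls in a CAT$(1)$ space are contractible. By Step 1 it is null-homotopic in $N$. Hence $M(\ca)$ is aspherical.
\end{proof}

\end{document}
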